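\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PL}{\mathcal{PL}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\hh}{\mathfrak{H}}
\newcommand{\T}{\mathfrak{t}}
\newcommand{\tc}{\mathfrak{t}_{co}}
\newcommand{\nd}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
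\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\len}[2]{\lVert #1\rVert_{#2}}

\title[Minimality and dimension three]{The compact-open topology on the homeomorphism group of a manifold without boundary is minimal exactly when the dimension is not three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S05, 22A05, 57K30, 57N20}

\begin{document}

\begin{abstract}
We prove that the compact-open topology on the homeomorphism group of a topological manifold without boundary is minimal if and only if the dimension is different from $3$. The same holds for groups of diffeomorphisms and of PL homeomorphisms. In dimension $3$ we construct a strictly coarser Hausdorff group topology, in which homeomorphisms supported in densely knotted tubes are close to the identity. We also prove that the homeomorphism group of the Hilbert cube, and of every Hilbert cube manifold, is minimal. This answers questions of Dikranjan and Megrelishvili, of de la Nuez Gonz\'alez, and of Uspenskij.
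\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper is about the following property.

\begin{definition}
A Hausdorff group topology on a group is \emph{minimal} if every strictly coarser group topology on that group fails to be Hausdorff.
\end{definition}

Compact groups have it, and so do many large transformation groups; see the survey \cite{DM}. Write $\HH(X)$ for the homeomorphism group of a space $X$ and $\tc$ for the compact-open topology, on $\HH(X)$ or on any of its subgroups. By a theorem of Arens \cite{Arens}, $\tc$ is a group topology when $X$ is Hausdorff, locally compact and locally connected. The next problem appears in \cite[Question 4.28]{DM} for compact manifolds and in \cite[Question 1]{dlN} in general.

\begin{question}\label{q:basic}
Which manifolds have a minimal homeomorphism group?
\end{question}

Gamarnik \cite{Gam} showed that $\HH([0,1]^m)$ is minimal only for $m=1$. Gartside and Glyn \cite{GG} proved minimality for all $1$-manifolds, with or without boundary. In higher dimensions a non-empty boundary is an obstruction \cite{Gam,CG}. The strongest positive results are due to de la Nuez Gonz\'alez, who treated surfaces in \cite{dlNs} and connected smooth manifolds without boundary in \cite{dlN}. There $\tc$ is shown to be minimal on the homeomorphism group in dimensions other than $3$ and $4$, and on the diffeomorphism group in dimensions other than $3$. That paper asks about dimension $3$, about PL manifolds, and whether minimality holds for all connected topological manifolds without boundary \cite[Questions 2--4]{dlN}.

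We answer Question \ref{q:basic} completely. Dimension $4$ and non-smoothable manifolds behave like the known cases, but dimension $3$ is a true exception.

\begin{thmx}\label{t:A}
Let $M$ be a connected topological manifold of dimension $m\geq1$, possibly with boundary. The compact-open topology on $\HH(M)$ is minimal if and only if either $m=1$, or $\partial M=\emptyset$ and $m\neq3$.
\end{thmx}

The same dichotomy holds in each category. Let $\HH_{c0}(M)$ be the group of final maps of compactly supported isotopies starting at the identity. Let $\DD_{c0}(M)$ and $\PL_{c0}(M)$ be its smooth and PL analogues.

\begin{thmx}\label{t:B}
Let $M$ be a topological manifold without boundary of dimension $m\geq 1$. Suppose that $\G\leq\HH(M)$ contains one of the following:
\begin{itemize}
\item $\HH_{c0}(M)$,
\item $\DD_{c0}(M)$, for some smooth structure on $M$,
\item $\PL_{c0}(M)$, for some PL structure on $M$.
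\end{itemize}
Then the compact-open topology on $\G$ is minimal if and only if $m\neq3$.
\end{thmx}

Among other homogeneous compacta, the Cantor set has a minimal homeomorphism group \cite{Gam,Usp1} and the Menger continua do not \cite{vM}. Uspenskij asked about the Hilbert cube $Q$ (see \cite[\S5]{Usp1}, \cite{Usp2} and \cite[\S1]{MP}). Our method answers this as well.

\begin{thmx}\label{t:C}
Let $X$ be a Hilbert cube manifold and $\HH_{c0}(X)\leq\G\leq\HH(X)$. Then the compact-open topology on $\G$ is minimal. In particular, $\HH(Q)$ is minimal.
\end{thmx}

Mann \cite{Mann} proved that for a compact manifold $M$ every homomorphism from $\HH(M)$ to a separable topological group is continuous. Thus the separable group topologies on $\HH(M)$ are exactly the group topologies contained in $\tc$. Theorem \ref{t:B} therefore completes the closed case of \cite[Corollary B]{dlN}.

\begin{corx}
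Let $M$ be a closed topological manifold of positive dimension. Then $\HH(M)$ has a unique separable Hausdorff group topology if and only if $\dim M\neq3$.
\end{corx}

These results follow from two more technical ones. The terms \emph{rich} and \emph{locally coarser} are defined in Section \ref{s:prelim}. The first means that the group contains the compactly supported isotopies of enough charts. The second is a weakening of $\T\subseteq\tc$. We write $\G[O]$ for the group of elements of $\G$ supported in $O$.

\begin{thmx}\label{t:E}
Let $X$ be a manifold without boundary of dimension different from $3$, or a Hilbert cube manifold, and let $\G\leq\HH(X)$ be rich. Every Hausdorff group topology on $\G$ that is locally coarser than $\tc$ contains $\tc$.
\end{thmx}

\begin{thmx}\label{t:F}
Let $M$ be a $3$-manifold without boundary. There is a Hausdorff group topology $\T_*\subseteq\tc$ on $\HH(M)$ with the following property. If $\G\leq\HH(M)$ is such that $\G[O]$ is transitive on $O$ for every connected open $O\subseteq M$, then $\T_*$ is strictly coarser than $\tc$ on $\G$.
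\end{thmx}

\subsection*{Outline of the paper}

Section \ref{s:prelim} fixes notation and lists the classical facts we use.

Sections \ref{s:segment} and \ref{s:flows} prove Theorem \ref{t:E}. In Section \ref{s:segment} we show that in a counterexample every neighbourhood of the identity contains all elements supported near a fixed straight segment. This intermediate goal is the ``density of arc compressions'' of \cite{dlN}. From that paper we also take the ideas of stretching small balls, of chaining short arcs, and of unknotting the result when $m\neq3$. Our argument runs in a single chart, so it needs neither a triangulation nor a smooth structure. In Section \ref{s:flows} we cut a flow into a bounded number of pieces and squeeze each piece towards finitely many segments. This replaces the Morse theory of isotopies in \cite{dlN}, and it also works in infinite dimensions.

Sections \ref{s:holes} and \ref{s:three} prove Theorem \ref{t:F} and are independent of the previous two. To an open $3$-cell we assign a number measuring how close it comes to containing the core of a given solid torus. The largest change in this number caused by a homeomorphism is a length function. Pushing along a thin straight tube can change the number a great deal. We show that pushing along a tube with many small knots cannot. The cut-and-paste argument involved is of the kind used for companion tori since Schubert \cite{Schubert}, and the minimax definition is reminiscent of spectral norms in symplectic topology \cite{Viterbo}.

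Section \ref{s:main} deduces Theorems \ref{t:A}, \ref{t:B} and \ref{t:C}. Section \ref{s:questions} discusses manifolds with boundary and what remains open.

\section{Preliminaries}\label{s:prelim}

\subsection*{Generalities}

All spaces are separable and metrizable. Unless stated otherwise, manifolds have positive dimension and no boundary. We put $Q=\prod_{i\geq1}[-1,1]$ and $Q_n=\prod_{i>n}[-1,1]$. A Hilbert cube manifold, or $Q$-manifold, is a space locally homeomorphic to open subsets of $Q$. Throughout, $X$ is a manifold or a $Q$-manifold with a compatible metric $d$.

The support of a homeomorphism is the closure of the set of points it moves. An isotopy $(\psi_s)_{s\in[0,1]}$ always starts at the identity. For a group topology $\T$ on $\G\leq\HH(X)$, we denote by $\nd$ the filter of neighbourhoods of the identity.

\begin{definition}\label{d:local}
The topology $\T$ is \emph{locally coarser than $\tc$} if for every compact $L\subseteq X$ and every $\V\in\nd$ there is $\epsilon>0$ such that $\V$ contains each $g\in\G[L]$ that moves all points by less than $\epsilon$.
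\end{definition}

This holds whenever $\T\subseteq\tc$. Since $L$ is compact, any compatible metric on $L$ may be used in the definition.

\subsection*{Bricks and charts}

A \emph{brick} is a space of one of two kinds:
\begin{itemize}
\item a finite product of open intervals;
\item a product $P\times Q$, where $P$ is a finite product of non-degenerate intervals at least one of which is half-open.
\end{itemize}
In the second case $P$ is homeomorphic to a closed half-space. Here and below, maps and isotopies of bricks of the first kind are taken to be smooth.

\begin{lemma}\label{l:shrink}
Let $\Pi$ be a brick, $Z\subseteq\Pi$ compact and $O\subseteq\Pi$ open and non-empty. There is a compactly supported isotopy $\psi$ of $\Pi$ with $\psi_1(Z)\subseteq O$.
\end{lemma}

\begin{proof}
For the first kind, contract radially towards a point of $O$ and cut off outside a large compact set. For the second kind, move enough factors from $Q$ to $P$ that $O\supseteq O'\times Q$ with $O'\subseteq P$ open and non-empty. After moving one more factor, $O'$ meets the boundary of the half-space $P$. Contract $P$ radially towards such a boundary point, cut off, and multiply by the identity of $Q$.
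\end{proof}

If $X$ is an $m$-manifold, let $F=\R^{m-1}$, with the maximum metric and base point $o=0$. If $X$ is a $Q$-manifold, let $F=[0,\infty)\times Q$, with coordinates $x_0,x_1,\dots$, metric $\sup_i2^{-i}|x_i-y_i|$ and base point $o=(1,0,0,\dots)$. In the latter case we write
\[
F=F_n\times Q_n,\qquad F_n=[0,\infty)\times[-1,1]^n,
\]
and note that $Q_n$ has diameter $2^{-n}$. In both cases $F$ is a brick.

A \emph{chart} is an open set $E\subseteq X$ together with an identification $E=\R\times F$. We give it the maximum metric. Every point of $X$ lies in a chart. For a $Q$-manifold this is because every point of $Q$ has arbitrarily small neighbourhoods that are bricks $P\times Q$ with $\dim P=n+2$ for some $n\geq 0$, and then $P\cong\R\times F_n$.

Let $\hh(E)\leq\HH(X)$ consist of the final maps of compactly supported isotopies of $E$, extended by the identity. If $X$ is finite-dimensional, these isotopies are required to be smooth in the coordinates of $E$. No compatibility between charts is assumed.

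\begin{definition}
A group $\G\leq\HH(X)$ is \emph{rich} if every point of $X$ lies in a chart $E$ with $\hh(E)\leq\G$.
\end{definition}

The groups $\HH_{c0}(X)$ and $\DD_{c0}(X)$ are rich, and so is every group containing one of them.

Suppose that $\G[O]\neq1$ for all non-empty open $O$, as is the case for rich groups. Then each such $\G[O]$ is non-abelian: a non-trivial $a\in\G[O]$ displaces some non-empty open $O'\subseteq O$, and so commutes with no non-trivial element of $\G[O']$. The next observation is standard; see \cite{GG,CG,MP}.

\begin{observation}\label{o:meet}
If $\G$ is rich and $\T$ is Hausdorff, then $\{g:gO\cap O\neq\emptyset\}\in\nd$ for every non-empty open $O\subseteq X$.
\end{observation}

\begin{proof}
Take non-commuting $a,b\in\G[O]$. The set $\{g:[gag^{-1},b]\neq1\}$ is open, contains the identity, and is contained in the given set.
\end{proof}

\subsection*{Arcs and $3$-manifolds}

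The following fact is the only source of the restriction on the dimension in Theorem \ref{t:E}.

\begin{fact}\label{f:unknot}
Let $m=2$ or $m\geq4$. Let $R\subseteq\R^m$ be an open box, $\alpha$ the intersection of $R$ with a line parallel to the first axis, and $\gamma$ a smooth, properly embedded line in $R$ that agrees with $\alpha$ outside a compact set. Then some compactly supported smooth isotopy of $R$ carries $\alpha$ onto $\gamma$.
\end{fact}

For $m\geq4$ this follows from general position and isotopy extension \cite{Hirsch}. For $m=2$ it follows from the smooth Schoenflies theorem and the connectedness of the group of compactly supported diffeomorphisms of the plane \cite{Smale}.

\begin{fact}[Moise \cite{Moise}]\label{f:moise}
Every $3$-manifold has a PL structure, unique up to PL homeomorphism. In particular, if an open subset $A$ of a PL $3$-manifold is homeomorphic to $\R^3$, then every compact subset of $A$ lies in the interior of a PL ball contained in $A$.
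\end{fact}

\begin{fact}[see \cite{Rolfsen}]\label{f:dehn}
If $C$ is the exterior of a non-trivial knot in $S^3$, then $\pi_1(\partial C)\to\pi_1(C)$ is injective.
\end{fact}

\section{Neighbourhoods of the identity contain the groups supported near a segment}\label{s:segment}

\begin{notation}\label{n:standing}
In this section and the next, $\G\leq\HH(X)$ is rich and $\T$ is a Hausdorff group topology on $\G$ that is locally coarser than $\tc$. Aiming at a contradiction, we assume $\tc\not\subseteq\T$.
\end{notation}

\begin{definition}
Let $\V\in\nd$. A compact set $A\subseteq X$ is \emph{$\V$-negligible} if $\G[O]\subseteq\V$ for some open $O\supseteq A$. It is \emph{negligible} if it is $\V$-negligible for every $\V\in\nd$. We apply the same terms to a path when they hold for its image.
\end{definition}

Points are negligible, by Definition \ref{d:local}. If $A$ is $\V$-negligible and $g\in\G$, then $gA$ is $g\V g^{-1}$-negligible.

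In a chart, we say that a path \emph{crosses} $[a,b]\times Z$ if it lies in this set and has one endpoint in $\{a\}\times Z$ and the other in $\{b\}\times Z$.

\begin{lemma}\label{l:cross}
There is a chart $E=\R\times F$ with $\hh(E)\leq\G$ and the following property. For all $a<b$, all non-empty open $\Pi\subseteq F$ and all $\V\in\nd$, some $\V$-negligible path crosses $[a,b]\times\Pi$.
\end{lemma}

\begin{proof}
Since $\tc\not\subseteq\T$, there are a compact set $K$ and an open set $O_0\supseteq K$ such that $\V K\not\subseteq O_0$ for all $\V\in\nd$. By compactness there is $p\in K$ such that $\V O\not\subseteq O_0$ for all $\V\in\nd$ and all neighbourhoods $O$ of $p$. Choose a chart $E\ni p$ with $\hh(E)\leq\G$, and a compact neighbourhood $L\subseteq E\cap O_0$ of $p$.

Given $\V\in\nd$, take a symmetric $\W\in\nd$ with $\W^3\subseteq\V$. Let $O\subseteq L$ be any path-connected open neighbourhood of $p$ so small that $\G[O]\subseteq\W$. By Observation \ref{o:meet} and the choice of $p$, some $g\in\W$ satisfies both $gO\cap O\neq\emptyset$ and $gO\not\subseteq O_0$. The set $gO$ is open and path-connected, and $\G[gO]\subseteq\V$. Hence there is a $\V$-negligible path in $L$ from $O$ to the frontier of $L$.

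The frontier is compact, so the endpoints of these paths have a cluster point $q\neq p$ as $\V$ and $O$ shrink. Thus, for every $\V$, there are $\V$-negligible paths in $L$ with endpoints arbitrarily close to $p$ and $q$. This property is preserved when $p$, $q$ and $L$ are moved by an element of $\hh(E)$. We may therefore assume that $p$ and $q$ have different $\R$-coordinates. Choose $a_0<b_0$ strictly between these coordinates, and let $Z$ be the projection of $L$ to $F$. Passing to subpaths, we see that for every $\V$ some $\V$-negligible path crosses $[a_0,b_0]\times Z$.

Now let $a,b,\Pi$ be given. Take a compactly supported isotopy of $\R$ carrying $[a_0,b_0]$ onto $[a,b]$, and one of $F$ carrying $Z$ into $\Pi$ (Lemma \ref{l:shrink}). Cut off each of them in the other variable and compose. This gives $g\in\hh(E)$ that takes paths crossing $[a_0,b_0]\times Z$ to paths crossing $[a,b]\times\Pi$. Apply $g$ to a $g^{-1}\V g$-negligible path.
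\end{proof}

We fix this chart until the end of Section \ref{s:flows}, and put $\alpha=[-1,1]\times\{o\}$.

\begin{lemma}\label{l:chain}
Let $\W\in\nd$ be symmetric and $k\in\G$. If the arc $k(\alpha)$ is a union of $n$ consecutive $\W$-negligible subarcs, then it is $\W^{2n-1}$-negligible.
\end{lemma}

\begin{proof}
Let the subarcs be $k([s_{j-1},s_j]\times\{o\})$, where $-1=s_0<\dots<s_n=1$. Choose open neighbourhoods $O_j$ of them with $\G[O_j]\subseteq\W$. For $j\geq2$, pushing to the left along the lines $\R\times\{x\}$ gives $e_j\in\hh(E)$, supported in $k^{-1}O_j$, that maps $[-1,s_j]\times\{o\}$ into $[-1,s_{j-1}]\times\{o\}$. Then $g=ke_2\cdots e_nk^{-1}$ belongs to $\W^{n-1}$ and maps $k(\alpha)$ into $O_1$. Finally, $\G[g^{-1}O_1]=g^{-1}\G[O_1]g\subseteq\W^{2n-1}$.
\end{proof}

\begin{lemma}\label{l:straight}
Assume that $X$ is not a $3$-manifold. Let $a<a'<b'<b$, and let $\Pi\subseteq F$ be an open ball about $o$ of radius less than $1/2$. Let $\sigma$ be a path crossing $[a',b']\times\Pi$ and $O$ an open set containing $\sigma$. Then there is $k\in\hh(E)$, supported in $(a,b)\times\Pi$, such that $k([a,b]\times\{o\})$ is a union of three consecutive subarcs contained in
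\[
[a,a']\times\Pi,\qquad O,\qquad [b',b]\times\Pi
\]
respectively.
\end{lemma}

\begin{proof}
If $X$ has dimension $1$, take $k=1$. Suppose that it has dimension $m=2$ or $m\geq4$, so that $\Pi$ is an open box. We may replace $\sigma$ by a simple polygonal path in $O$ that crosses $[a',b']\times\Pi$ and meets the two end faces only at its endpoints. Join its left endpoint to $(\frac{a+a'}2,o)$ by a straight segment, and continue along the axis $\R\times\{o\}$ to $(a,o)$. Do the same on the right. The resulting arc is simple. Rounding its corners gives a smooth arc that agrees with the axis near its ends and splits into three subarcs as required. Now apply Fact \ref{f:unknot}.

Suppose that $X$ is a $Q$-manifold. For large $n$ we have $\Pi=P\times Q_n$, where $P\subseteq F_n$ is a product of intervals. Let $P^\circ$ be the interior of $P$ in $\R^{n+1}$. The maps
\[
x\longmapsto o+(1-\tfrac1n)(x_0-1,x_1,\dots,x_n,0,0,\dots)
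\]
send $\Pi$ into $P^\circ\times\{0\}$ and converge uniformly on $\Pi$ to the identity. So we may assume that $\sigma$ lies in $[a',b']\times P^\circ\times\{0\}$ for some $n\geq2$. Apply the previous case to the box $(a,b)\times P^\circ$, which has dimension $n+2\geq4$, and multiply by the identity of $Q_n$.
\end{proof}

\begin{proposition}\label{p:segment}
If $X$ is not a $3$-manifold, then $\alpha$ is negligible.
\end{proposition}

\begin{proof}
Let $\V\in\nd$ be symmetric. It is enough to show that $\alpha$ is $\V^3$-negligible. Let $\epsilon$ be given by Definition \ref{d:local} for $\V$ and the product of $[-1,1]$ with the closed ball of radius $1/2$ about $o$. Choose $-1=t_0<\dots<t_r=1$ with $t_i-t_{i-1}<\epsilon$, and then a symmetric $\W\in\nd$ with $\W^{6r}\subseteq\V$.

The points $(t_i,o)$ are negligible. So there are $\delta>0$ and a ball $\Pi$ about $o$, of diameter less than $\min\{\epsilon,1/2\}$, such that the sets $[t_i-\delta,t_i+\delta]\times\overline\Pi$ are pairwise disjoint and $\W$-negligible.

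By Lemma \ref{l:cross}, each $[t_{i-1}+\delta,t_i-\delta]\times\Pi$ is crossed by a $\W$-negligible path. Lemma \ref{l:straight} then gives $k_i\in\hh(E)$, supported in $(t_{i-1},t_i)\times\Pi$, such that $k_i([t_{i-1},t_i]\times\{o\})$ is a union of three consecutive $\W$-negligible arcs.

Put $k=k_1\cdots k_r$. By Lemma \ref{l:chain}, the arc $k(\alpha)$ is $\W^{6r-1}$-negligible, and hence $\V$-negligible. The $k_i$ are supported in disjoint sets of diameter less than $\epsilon$, so $k\in\V$. Therefore $\alpha$ is $\V^3$-negligible.
\end{proof}

\section{Squeezing flows and the proof of Theorem \ref{t:E}}\label{s:flows}

We keep Notation \ref{n:standing} and assume that $X$ is not a $3$-manifold.

Let $(\Phi_s)_{s\in\R}$ be the flow of a non-zero smooth vector field on $\R$ supported in $[-1,1]$. Let $\mathcal C$ be the additive group of compactly supported continuous real functions on $F$, taken to be smooth if $F=\R^{m-1}$. The formula
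\[
f_u(t,x)=(\Phi_{u(x)}(t),x)
\]
defines an injective homomorphism $u\mapsto f_u$ from $\mathcal C$ to $\hh(E)$. We will show that its image lies in every $\V\in\nd$.

Fix a smooth $\lambda\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. A compactly supported isotopy $\psi$ of $F$ defines an element $\hat\psi\in\hh(E)$ by $\hat\psi(t,x)=(t,\psi_{\lambda(t)}(x))$, and
\begin{equation}\label{e:conj}
\hat\psi f_u\hat\psi^{-1}=f_{u\circ\psi_1^{-1}}.
\end{equation}

Call an open set $O\subseteq F$ \emph{$\V$-light} if $f_u\in\V$ for every $u\in\mathcal C$ supported in $O$. By a partition of unity, a union of $N$ sets that are $\W$-light is $\W^N$-light.

\begin{observation}\label{o:dense}
For every $\V\in\nd$, each non-empty open $O\subseteq F$ contains a non-empty $\V$-light open set.
\end{observation}

\begin{proof}
By Lemma \ref{l:shrink}, choose $\psi$ with $\psi_1(o)\in O$. By Proposition \ref{p:segment}, the point $o$ has a $\hat\psi^{-1}\V\hat\psi$-light neighbourhood $O'$. By \eqref{e:conj}, the set $\psi_1(O')\cap O$ is $\V$-light.
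\end{proof}

The point of the next lemma is that $\epsilon$ does not depend on $r$.

\begin{lemma}\label{l:bricks}
For every compact $L\subseteq F$ and every $\V\in\nd$ there is $\epsilon>0$ with the following property. If $\Pi_1,\dots,\Pi_r\subseteq L$ are pairwise disjoint bricks, open in $F$ and of diameter less than $\epsilon$, then their union is $\V$-light.
\end{lemma}

\begin{proof}
Take a symmetric $\W\in\nd$ with $\W^3\subseteq\V$. Let $\epsilon$ be given by Definition \ref{d:local} for $\W$ and $[-2,2]\times L$. Given the bricks, choose $\W_1\in\nd$ with $\W_1^r\subseteq\W$, and non-empty $\W_1$-light open sets $O_i\subseteq\Pi_i$. Then $\bigcup_iO_i$ is $\W$-light.

Let $u\in\mathcal C$ be supported in $\bigcup_i\Pi_i$. By Lemma \ref{l:shrink} there is an isotopy $\psi$, compactly supported in $\bigcup_i\Pi_i$, such that $\psi_1(\supp u)\subseteq\bigcup_iO_i$. It preserves each $\Pi_i$, so $\hat\psi\in\W$. By \eqref{e:conj}, $f_u\in\hat\psi^{-1}\W\hat\psi\subseteq\V$.
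\end{proof}

\begin{corollary}\label{c:finite}
Let $Z$ be a compact subset of $F$ if $F=\R^{m-1}$, or of some $F_n\times\{0\}$ if $F=[0,\infty)\times Q$. Then $Z$ has a $\V$-light neighbourhood for every $\V\in\nd$.
\end{corollary}

\begin{proof}
The intervals $((j-1)\rho,(j+1)\rho)$, $j\in\mathbb Z$, cover $\R$. Sorted by the parity of $j$, they form two families of pairwise disjoint intervals. Taking products, we cover $\R^{m-1}$ by $N=2^{m-1}$ families of pairwise disjoint small boxes. In the same way we cover $F_n$ by $N=2^{n+1}$ families of pairwise disjoint, relatively open small boxes. In the second case we multiply each box by one small open brick containing $0$ in $Q_n$.

In both cases, then, $Z$ is covered by $N$ finite families of pairwise disjoint open bricks. The bricks can be taken arbitrarily small and inside a fixed compact neighbourhood $L$ of $Z$, while $N$ stays fixed. Choose $\W\in\nd$ with $\W^N\subseteq\V$, and apply Lemma \ref{l:bricks} with $L$ and $\W$ to each family.
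\end{proof}

\begin{proof}[Proof of Theorem \ref{t:E}]
Suppose that the theorem fails, so that we are in the setting of Notation \ref{n:standing}. Fix a non-zero $u\in\mathcal C$. We claim that $f_u\in\V$ for every $\V\in\nd$, which contradicts the assumption that $\T$ is Hausdorff. If $X$ is finite-dimensional, this is Corollary \ref{c:finite} with $Z=\supp u$.

Let $X$ be a $Q$-manifold, and suppose $\supp u\subseteq[0,R]\times Q$. Take a symmetric $\W\in\nd$ with $\W^6\subseteq\V$. Let $\epsilon$ be given by Definition \ref{d:local} for $\W$ and $[-2,2]\times[0,R+1]\times Q$. Choose $n$ with $2^{-n}<\epsilon$ and put $Y=[0,R]\times[-1,1]^n$. By Corollary \ref{c:finite} there is an open neighbourhood $O$ of $0$ in $Q_n$ such that $Y\times O$ lies in a $\W$-light set.

Write $u=u_++u_-$, where $u_\pm$ is supported in $Y\times Z_\pm$ and
\[
Z_\pm=\{z\in Q_n:\pm z_{n+1}\geq-1/2\}.
\]
The set $Z_+$ is a compact subset of the brick $\{z_{n+1}>-1\}$. So Lemma \ref{l:shrink} gives an isotopy $\theta$ of $Q_n$ with $\theta_1(Z_+)\subseteq O$. Let $\mu\colon F_n\to[0,1]$ be continuous, equal to $1$ on $Y$, and zero where $x_0\geq R+1$. Put $\psi_s(y,z)=(y,\theta_{s\mu(y)}(z))$.

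The map $\hat\psi$ changes only the $Q_n$-coordinates, so $\hat\psi\in\W$. The function $u_+\circ\psi_1^{-1}$ is supported in $Y\times O$. Hence $f_{u_+}\in\W^3$ by \eqref{e:conj}. Likewise $f_{u_-}\in\W^3$, and so $f_u\in\W^6\subseteq\V$.
\end{proof}

\section{Cycles passing through a knotted hole}\label{s:holes}

In this section and the next, $M$ is a $3$-manifold with a fixed PL structure. Chains are compact, PL, and have coefficients in $\mathbb Z/2$; we identify them with their supports. Homology also has coefficients in $\mathbb Z/2$. A \emph{cell} is an open subset of $M$ homeomorphic to $\R^3$. The group $\HH(M)$ permutes the cells.

\begin{definition}
A \emph{knotted hole} in a PL ball $B\subseteq M$ is a regular neighbourhood $N\cong D^2\times[-1,1]$ of a properly embedded knotted arc in $B$, with $N\cap\partial B=D^2\times\{\pm1\}$. The discs $D^2\times\{t\}$ with $|t|<1$ are its \emph{cross-sections}.
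\end{definition}

The set $C=\overline{B\setminus N}$ is then the exterior of a non-trivial knot. A cross-section $D$ meets $C$ exactly in $\partial D$, which is an essential curve on the torus $\partial C$.

The following lemma says that if a cell contains a cycle passing through the hole, then it connects the strands in pairs without leaving the vicinity of $B$. It is false for an unknotted hole, where two strands can be separated by a disc.

\begin{lemma}\label{l:key}
Let $B,N,C,D$ be as above, and let $\Omega$ be an open neighbourhood of $B$. Let $A$ be a cell and $z$ a $1$-cycle in $A$. Suppose that $z$ is disjoint from $C$ and meets $D$ transversely in an even number of points. Then $z\cap D$ is the boundary of a $1$-chain in $A\cap\Omega$.
\end{lemma}

\begin{proof}
Consider the compact PL $3$-submanifolds $P\subseteq M$, not necessarily connected, such that:
\begin{enumerate}[(a)]
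\item $z\subseteq\inte P$, and $\partial P$ is a disjoint union of spheres in general position with respect to $\partial C$;
\item any two points of $z\cap D$ that are joined by a path in $P\cap\Omega$ are also joined by a path in $A\cap\Omega$.
\end{enumerate}
By Fact \ref{f:moise}, a suitable ball in $A$ has these properties. Choose $P$ so that the number of circles in $\partial P\cap\partial C$ is least.

\smallskip
\emph{Step 1: every circle of $\partial P\cap\partial C$ is essential in $\partial C$.}
Otherwise an innermost inessential circle bounds a disc $\Delta\subseteq\partial C$ with $\Delta\cap\partial P=\partial\Delta$. Thicken $\Delta$ to a ball $H=\Delta\times[-1,1]\subseteq\Omega\setminus z$ with $H\cap\partial P=\partial\Delta\times[-1,1]$. Replace $P$ by $\overline{P\setminus H}$ if $\Delta\subseteq P$, and by $P\cup H$ otherwise. This replaces one boundary sphere by two, preserves (a), and removes one circle of intersection.

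It also preserves (b). In the first case this is clear, since $P$ gets smaller. In the second case $P\cap H$ is a connected annulus in $\Omega$, so any passage of a path through $H$ can be rerouted along it. This contradicts the choice of $P$.

\smallskip
\emph{Step 2: $\partial D$ is isotopic in $\partial C$ to a curve disjoint from $\partial P$.}
We may assume $\partial P\cap\partial C\neq\emptyset$. A circle that is innermost on $\partial P$ bounds a disc $\Delta\subseteq\partial P$ with $\Delta\cap\partial C=\partial\Delta$. By Step 1 and Fact \ref{f:dehn}, $\Delta$ does not lie in $C$. So $\Delta$ and $D$ are both properly embedded in $M\setminus\inte C$.

In an orientable $3$-manifold, the boundaries of two properly embedded discs have algebraic intersection number zero. This applies to $\partial\Delta$ and $\partial D$ even if $M$ is not orientable, because $B$ and $\Delta$ lift to the universal cover. Two essential simple closed curves on a torus with intersection number zero are isotopic. A nearby parallel copy of $\partial\Delta$ is therefore the required curve.

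\smallskip
\emph{Step 3: counting.}
Extend the isotopy of Step 2 to an ambient isotopy supported in a thin neighbourhood of $\partial C$ in $\Omega\setminus z$. It moves $D$ to a disc $D'\subseteq\Omega$ with $z\cap D'=z\cap D$ and $\partial D'\cap\partial P=\emptyset$. After a small perturbation near $\partial P$, the intersection $D'\cap\partial P$ consists of finitely many circles.

Each such circle $\gamma$ bounds a disc $D_\gamma\subseteq D'$ and also a disc in $\partial P$. The sum of the two discs is a $2$-cycle. Its intersection number with $z$ is zero modulo $2$, since $z$ bounds in $A$. As $z$ misses $\partial P$, the disc $D_\gamma$ contains an even number of points of $z$. By hypothesis, so does $D'$.

Up to its frontier, each component of $D'\setminus\partial P$ is obtained from $D'$, or from some $D_\gamma$, by deleting finitely many disjoint discs $D_{\gamma'}$. Hence each component contains an even number of points of $z$. A component that meets $z$ lies in $P\cap\Omega$. So the points of $z\cap D$ can be joined in pairs by paths in $P\cap\Omega$. By (b), they can be joined in pairs by paths in $A\cap\Omega$.
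\end{proof}

\section{A coarser topology in dimension three}\label{s:three}

\subsection*{The length functions}

Let $\varphi\colon S^1\times\R^2\to M$ be an open topological embedding. Write $T$ for its image and
\[
T_s=\varphi(S^1\times\{x:|x|<s\}),\qquad s>0.
\]
Call a $1$-cycle in $T$ \emph{essential} if its class in $H_1(T)$ is non-zero. For a cell $A$ and $g\in\HH(M)$, define
\begin{align*}
c_\varphi(A)&=\inf\bigl(\{1\}\cup\{s\in(0,1]:A\cap T_s\text{ contains an essential cycle}\}\bigr),\\
\len g\varphi&=\sup_A|c_\varphi(gA)-c_\varphi(A)|,
\end{align*}
where the supremum is over all cells. Since $\HH(M)$ permutes the cells and $c_{f\varphi}(fA)=c_\varphi(A)$, we have
\[
\len1\varphi=0,\quad \len{g^{-1}}\varphi=\len g\varphi,\quad \len{gh}\varphi\leq\len g\varphi+\len h\varphi,\quad \len{fgf^{-1}}{f\varphi}=\len g\varphi.
\]
Therefore the finite intersections of the sets $\{g:\len g\varphi<\eta\}$, for all $\varphi$ and all $\eta>0$, form a base of neighbourhoods of the identity for a group topology on $\HH(M)$. This is the topology $\T_*$.

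\begin{lemma}\label{l:hausdorff}
The topology $\T_*$ is Hausdorff and is contained in $\tc$.
\end{lemma}

\begin{proof}
If $g\neq1$, there is a cell $A$ with $gA\cap A=\emptyset$. Choose $\varphi$ with image in $A$. Then $c_\varphi(A)=0$ and $c_\varphi(gA)=1$, so $\len g\varphi=1$.

Now fix $\varphi$ and $\eta>0$. Suppose that $g$ is sufficiently close to the identity on the compact set $\overline{T_1}$. Then $g(T_s)\subseteq T_{s+\eta}$ for all $s\leq1$, and $g|_{T_1}$ is homotopic in $T$ to the inclusion. Hence $c_\varphi(gA)\leq c_\varphi(A)+\eta$ for every cell $A$. If $g^{-1}$ satisfies the same closeness condition, we get $\len g\varphi\leq\eta$.
\end{proof}

\subsection*{Knotted tubes}

\begin{definition}
A \emph{$\delta$-tube} is a PL ball $U=D^2\times[0,r+1]$ in $M$ for which there are PL balls $B_1,\dots,B_r\subseteq M$ such that:
\begin{itemize}
\item $B_i\cap U=D^2\times[i-\frac14,i+\frac14]$ is a knotted hole in $B_i$;
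\item the balls $B_i$ and the pieces $U_j=D^2\times[j,j+1]$, $0\leq j\leq r$, all have diameter less than $\delta$.
\end{itemize}
\end{definition}

For every $\delta>0$, any two points $p,q$ in the same component of $M$ lie in the interior of a $\delta$-tube. Indeed, take a polygonal arc containing them in its interior, and subdivide it finely at points other than $p$ and $q$. Tie a very small trefoil at each point of the subdivision, and thicken the result slightly.

\begin{proposition}\label{p:tube}
For every $\varphi$ and $\eta>0$ there is $\delta>0$ such that $\len h\varphi\leq\eta$ for every $h\in\HH(M)$ supported in the interior of a $\delta$-tube.
\end{proposition}

\begin{proof}
By the compactness of $\overline{T_1}$ we can choose $\delta$ with the following property. For every $s\leq1$, each set of diameter less than $3\delta$ that meets $T_s$ lies both in $T_{s+\eta}$ and in a contractible open subset of $T$.

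Let $h$ be supported in the interior of a $\delta$-tube $U$. Let $A$ be a cell, $s\leq1$, and $\ell$ an essential cycle in $A\cap T_s$. We will find an essential cycle in $hA\cap T_{s+\eta}$. This gives $c_\varphi(hA)\leq c_\varphi(A)+\eta$, and applying the same to $h^{-1}$ and $hA$ finishes the proof. The idea is that $h(\ell)$ is $\ell$ with long fingers inside $U$, and Lemma \ref{l:key} lets us cut these off within $hA$.

Subdivide $\ell$ finely and write $\ell=\ell_0+\ell_1$, where $h$ fixes $\ell_0$ pointwise and $\ell_1\subseteq\inte U$. The singular chain $h(\ell_1)$ lies in the open set $hA\cap\inte U$ and has boundary $\partial\ell_0$. Replace it by a PL chain $z_1$ in that set with the same boundary. Then $z=\ell_0+z_1$ is a cycle in $hA$, and
\[
w=z+\ell
\]
is a cycle in $\inte U$.

Let $D_i=D^2\times\{i\}$ for $1\leq i\leq r$. After moving these levels slightly, we may assume that $w$ is transverse to each $D_i$. The number of points in $w\cap D_i$ is even, since $D_i$ separates $U$. Choose open sets $\Omega_i\supseteq B_i$ of diameter less than $\delta$. We pick $1$-chains $y_i$ in $\Omega_i$ with $\partial y_i=w\cap D_i$ as follows.
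\begin{itemize}
\item If $\Omega_i$ meets $\ell$, take any such chain in $B_i$.
\item If $\Omega_i$ misses $\ell$, then $z$ agrees with $w$ in $\Omega_i$. In particular $z$ is disjoint from $\overline{B_i\setminus U}$. Lemma \ref{l:key}, applied to the cell $hA$, allows us to take $y_i\subseteq hA\cap\Omega_i$.
\end{itemize}

Put $y_0=y_{r+1}=0$ and $\Omega_0=\Omega_{r+1}=\emptyset$. For $0\leq j\leq r$, the chain
\[
v_j=(w\cap U_j)+y_j+y_{j+1}
\]
is a cycle in the set $Y_j=\Omega_j\cup U_j\cup\Omega_{j+1}$, which has diameter less than $3\delta$. Moreover $\sum_jv_j=w$. Call $j$ \emph{near} if $Y_j$ meets $\ell$, and \emph{far} otherwise. Consider the cycle
\[
\ell'=\ell+\sum_{j\text{ near}}v_j=z+\sum_{j\text{ far}}v_j.
\]

If $j$ is near, then by the choice of $\delta$ the cycle $v_j$ lies in $T_{s+\eta}$ and bounds in $T$. So the first expression shows that $\ell'$ is an essential cycle in $T_{s+\eta}$.

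If $j$ is far, then $w\cap U_j=z\cap U_j$ lies in $hA$, and so do $y_j$ and $y_{j+1}$. So the second expression shows that $\ell'\subseteq hA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:F}]
By Lemma \ref{l:hausdorff}, it remains to show that $\T_*$ and $\tc$ differ on $\G$. Fix distinct points $p,q$ in one component of $M$. For each $n$, choose a $\frac1n$-tube whose interior contains both. By hypothesis there is $h_n\in\G$, supported in that interior, with $h_n(p)=q$. By Proposition \ref{p:tube}, $\len{h_n}\varphi\to0$ for every $\varphi$. Thus $h_n\to1$ in $\T_*$, whereas $h_n$ does not even converge to the identity pointwise.
\end{proof}

\section{Proof of Theorems \ref{t:A}, \ref{t:B} and \ref{t:C}}\label{s:main}

Theorem \ref{t:C} is immediate from Theorem \ref{t:E}. For the PL case of Theorem \ref{t:B} we use the standard criterion for dense subgroups.

\begin{fact}[\cite{Steph,Ban}]\label{f:dense}
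A dense subgroup $H$ of a Hausdorff topological group $G$ is minimal if and only if $G$ is minimal and $H$ meets every non-trivial closed normal subgroup of $G$ non-trivially.
\end{fact}

\begin{proof}[Proof of Theorem \ref{t:B}]
In all three cases $\G[O]$ is transitive on each connected open set $O$. So if $m=3$, then $\tc$ is not minimal, by Theorem \ref{t:F}. Assume $m\neq3$. In the first two cases $\G$ is rich, and Theorem \ref{t:E} applies.

Suppose $\PL_{c0}(M)\leq\G$. We claim that the closure $\overline\G$ of $\G$ in $\HH(M)$ is rich. Every point lies in a PL chart $E=\R^m$, and $\G$ contains all compactly supported PL homeomorphisms of $E$, by the Alexander trick. The group $\hh(E)$ is generated by maps $\mathrm{id}+v$, where $v$ is smooth, compactly supported, and has Lipschitz constant as small as we wish. Interpolate $v$ linearly on finer and finer rescalings of a fixed periodic triangulation of $\R^m$. The interpolants $v_n$ have Lipschitz constant less than $1$, are supported in a fixed compact set, and converge uniformly to $v$. So $\mathrm{id}+v_n\in\G$ and $\mathrm{id}+v\in\overline\G$. This proves the claim, and $\overline\G$ is minimal by Theorem \ref{t:E}.

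Let $K$ be a non-trivial normal subgroup of $\overline\G$. Choose $g\in K$ and a non-empty open set $O$ with $gO\cap O=\emptyset$, and take non-commuting $a,b\in\G[O]$. With the convention $[x,y]=xyx^{-1}y^{-1}$, we have $1\neq[a,b]=[[a,g],b]\in K\cap\G$. By Fact \ref{f:dense}, $\G$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
The case $\partial M=\emptyset$ is contained in Theorem \ref{t:B}, and the case $m=1$ is proved in \cite{GG}. For $m\geq2$ and $\partial M\neq\emptyset$ we recall the argument of \cite{Gam,CG,dlN}.

Let $\tc^\partial$ be the topology on $\HH(M)$ induced by the compact-open topology of $\HH(\inte M)$. It is a Hausdorff group topology contained in $\tc$. In a boundary chart $\R^{m-1}\times[0,\infty)$, choose homeomorphisms $h_n$ supported in $[-2,2]^{m-1}\times[0,1/n]$ that send the origin to $(1,0,\dots,0)$. They converge to the identity in $\tc^\partial$ but not in $\tc$.
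\end{proof}

\section{Questions and remarks}\label{s:questions}

\subsection*{Manifolds with boundary}

The group $\HH(M)$ acts faithfully on $\inte M$ as a rich group. Any group topology coarser than the compact-open topology of $M$ is locally coarser than that of $\inte M$. Theorem \ref{t:E} therefore gives the following.

\begin{corollary}
Let $M$ be a topological manifold with boundary, of dimension different from $3$. Then $\tc^\partial$ is the least Hausdorff group topology on $\HH(M)$ contained in $\tc$.
\end{corollary}

Conjecture 1 of \cite{dlN} proposes that the group topologies below $\tc$ all arise by disregarding some boundary components. The corollary confirms the lower bound that this predicts for Hausdorff topologies, but the full list is longer.

For the closed $2$-disc, the conjecture allows only $\tc^\partial$ and $\tc$. Let $\T'$ be the coarsest topology containing $\tc^\partial$ for which restriction to the boundary circle is continuous. This is a group topology between the two. The sequence $h_n$ above shows that $\T'\neq\tc^\partial$. Now take homeomorphisms supported in $[-2,2]\times[1/2n,1/n]$ that move some point a distance $1$. They converge to the identity in $\T'$ but not in $\tc$, so $\T'\neq\tc$.

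\subsection*{Further questions}

We have not determined all the group topologies below $\tc$ in dimension $3$.

\begin{question}
Let $M$ be a $3$-manifold without boundary. Is $\T_*$ minimal? Is it the least Hausdorff group topology on $\HH(M)$ contained in $\tc$?
\end{question}

\begin{question}
For $M=S^3$, what is the completion of $(\HH(M),\T_*)$ with respect to the two-sided uniformity?
\end{question}

\end{document}
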